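\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assV}{Assumption (V)}
\newtheorem*{assK}{Assumption (K)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\bx}{Box}

\begin{document}
\title[Condensation at fixed low temperature]{Condensation and unbounded clusters at fixed low temperature in a continuous classical many-body system}
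\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study classical particles in $\R^d$, $d\ge2$, with a radial pair potential of finite range that has a repulsive core and an attractive tail. Jansen, K\"onig and Metzger determined the cluster size distribution in the limit of vanishing temperature and density. They left open whether unbounded clusters form at a fixed temperature, above a density of order $\e^{-\beta\nu^*}$. We prove this when the attractive tail is sufficiently long. For every large $\beta$ there is a sharp saturation density $\rho_\sat(\beta)=\e^{-\beta(\nu^*+o(1))}$. Up to it, the rate function has a unique minimiser and all mass lies in bounded clusters. Beyond it, the free energy is affine and every minimiser puts mass into unbounded clusters. In particular, the system has a first-order phase transition. Without any condition on the length of the tail, we prove that unbounded clusters form at low temperature for every chemical potential above the ground-state energy per particle.
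\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Let $X$ be a configuration of $N$ particles in a cube $\Lambda=[0,L]^d$, $d\ge2$, with energy
\[
U(X)=\sum_{\{x,y\}\subset X}v(|x-y|).
\]
The potential $v$ is repulsive at short distances, attractive further out, and of finite range. Joining nearby particles splits $X$ into clusters.

Jansen, K\"onig and Metzger \cite{JKM} proved a large deviations principle for the cluster sizes at inverse temperature $\beta$ and density $\rho$. They then computed the $\Gamma$-limit of the rate function as $\beta\to\infty$ and $-\beta^{-1}\log\rho\to\nu$. Their result singles out a number $\nu^*>0$: in this limit the typical cluster stays bounded if $\nu>\nu^*$, and grows if $\nu<\nu^*$. The growth occurs only as $\beta\to\infty$, so it is compatible with all clusters being bounded at every positive temperature. The authors point this out, and record the conjecture that there is a true transition at a density of order $\e^{-\beta\nu^*}$ \cite[Sections 1.4 and 1.6]{JKM}.

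This paper has two aims:
\begin{itemize}
\item[(i)] to prove the conjecture for potentials whose attractive tail is long but finite, and to show that the transition is of first order;
\item[(ii)] to locate the formation of unbounded clusters in terms of the chemical potential, for tails of any length.
\end{itemize}
Section~\ref{s11} fixes the model. The results on (i) and (ii) are stated in Sections~\ref{s12} and~\ref{s13}, and Section~\ref{s14} discusses related work and open problems.

\subsection{The model and its rate function}\label{s11}
We work under the hypotheses of \cite{JKM}, with a growth condition at the origin added.

\begin{assV}
The potential $v\colon[0,\infty)\to\R\cup\{\infty\}$ has the following properties.
\begin{itemize}
\item[(1)] For some $r_{\rm hc}\ge0$ it is infinite on $(0,r_{\rm hc})$, finite on $(r_{\rm hc},\infty)$ and continuous on $[r_{\rm hc},\infty)$.
\item[(2)] $r^dv(r)\to\infty$ as $r\downarrow0$.
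\item[(3)] For some $0<\delta<b<\infty$ it is negative on $(b-\delta,b)$ and vanishes on $[b,\infty)$.
\end{itemize}
\end{assV}

Condition (2) holds whenever there is a hard core. Stability follows from (V); see \eqref{stab}.

Fix $R>b$. \emph{Clusters} are the connected components of the graph that joins particles at distance at most $R$. Let $N_k$ be the number of clusters with $k$ particles. Let $f(\beta,\rho)$ be the free energy per unit volume; it is finite and convex for $\rho$ below the close packing density $\rho_{\rm cp}\le\infty$. By \cite[Theorem 1.1]{JKM}, under the canonical Gibbs measure $\mathbb P^{(N)}_{\beta,\Lambda}$ and as $N/|\Lambda|\to\rho\in(0,\rho_{\rm cp})$, the sequence $(N_k/|\Lambda|)_{k}$ satisfies a large deviations principle in the product topology with speed $|\Lambda|$. The rate function $J_{\beta,\rho}$ is finite only on the compact set of sequences $\brho=(\rho_k)_k$ with $\sum_kk\rho_k\le\rho$. The number
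\[
\rho_\infty:=\rho-\sum_{k\ge1}k\rho_k
\]
is the density of particles in \emph{unbounded clusters}.

Let $E_k$ be the ground-state energy of $k$ particles, and put
\[
e_\infty:=\lim_{k\to\infty}\frac{E_k}k=\inf_k\frac{E_k}k,\qquad \nu^*:=\inf_k(E_k-ke_\infty).
\]
Then $\nu^*>0$ \cite[Lemma 1.3]{JKM}. The cluster partition function is
\[
Z_k^\cl(\beta):=\frac1{k!}\int\e^{-\beta U(\{0,x_2,\dots,x_k\})}\1\big\{\{0,x_2,\dots,x_k\}\text{ is connected}\big\}\,\dd x_2\cdots\dd x_k .
\]
By \cite[Lemmas 4.3 and 4.4 and their proofs]{JKM}, this expression without the Boltzmann factor is at most $C^k$, and
\begin{equation}\label{Zk}
Z_k^\cl(\beta)\le C^k\e^{-\beta E_k},\qquad\lim_{\beta\to\infty}\beta^{-1}\log Z^\cl_k(\beta)=-E_k .
\end{equation}

The pressure is $p(\mu):=\sup_\rho(\mu\rho-f(\beta,\rho))$. We call $\mu$ a \emph{chemical potential for} $\rho\in(0,\rho_{\rm cp})$ if $\rho$ attains the supremum, that is, if $p'_-(\mu)\le\rho\le p'_+(\mu)$. Every such $\rho$ has a chemical potential. We write
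\[
w_k(\mu):=\e^{\beta\mu k}Z_k^\cl(\beta),\qquad V_R:=|B(0,R)|.
\]

\subsection{Condensation at fixed temperature}\label{s12}
Our main result concerns the potentials
\begin{equation}\label{kac}
v(|x|)=v_0(|x|)-\alpha\varphi_b(x),\qquad\varphi_b(x):=b^{-d}\varphi(|x|/b),
\end{equation}
where $v_0$ has range at most $1$, and $b$ is large but fixed. Let $U_0$ be the energy built from $v_0$. For $\alpha\ge0$ put
\begin{equation}\label{m}
m(\alpha):=\inf_{\ell>0}\ \inf_{\emptyset\ne X\subset[0,\ell]^d}\Big(\frac{U_0(X)}{\#X}-\frac\alpha2\,\frac{\#X}{(\ell+1)^d}\Big).
\end{equation}
This is the ground-state energy per particle with the tail treated as a mean field.

\begin{assK}\leavevmode
\begin{itemize}
\item[(1)] $v_0$ satisfies (V)(1) and (V)(2), and vanishes on $[1,\infty)$.
\item[(2)] $\varphi$ is continuous, positive on $[0,1)$ and zero on $[1,\infty)$, and $\int_{\R^d}\varphi(|x|)\,\dd x=1$.
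\item[(3)] $m(\alpha)<m(0)$, and there is a number $\rho_+$ with $m(\alpha+t)=m(\alpha)-\frac12\rho_+t+O(t^2)$ as $t\to0$.
\end{itemize}
\end{assK}

For $b>1$, the potential \eqref{kac} then satisfies (V). The function $m$ is concave and nonincreasing, and it is finite by Lemma~\ref{rep} and \eqref{attr}. Hence (K)(3) holds for Lebesgue-almost every $\alpha$ above $\alpha_0:=\sup\{\alpha:m(\alpha)=m(0)\}$. One has $\alpha_0\le2|m(0)|$ in all cases. Moreover $\alpha_0=0$ if $v_0\ge0$, or if the $N$-particle ground states of $v_0$ have diameter $O(N^{1/d})$, as in \cite[Assumption 1.7]{JKM}. Periodic repetition of $X$ in \eqref{m} shows that $0<\rho_+\le\rho_{\rm cp}$.

For hard spheres, $m(\alpha)=-\alpha\rho_{\rm cp}/2$. So every $\alpha>0$ is allowed, and $\rho_+=\rho_{\rm cp}$. In dimensions two and three, $v_0$ may also be a truncated and shifted Lennard--Jones potential.

\begin{theorem}[Condensation]\label{main}
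Let $d\ge2$, assume \textup{(K)}, and let $\bar\rho\in(0,\rho_+)$. For every sufficiently large $b$ and every $R>b$ there are $\bar\beta,c>0$ and a function $\rho_\sat\colon[\bar\beta,\infty)\to(0,\bar\rho)$ with
\begin{equation}\label{satlim}
\lim_{\beta\to\infty}\beta^{-1}\log\rho_\sat(\beta)=-\nu^*,
\end{equation}
such that the following holds for the potential \eqref{kac} and every $\beta\ge\bar\beta$.
\begin{itemize}
\item[(1)] Free energy: $f(\beta,\cdot)$ is strictly convex on $(0,\rho_\sat]$ and affine on $[\rho_\sat,\bar\rho]$. The slope $\mu_\sat(\beta)$ of the affine piece tends to $e_\infty$ as $\beta\to\infty$.
\item[(2)] Gas: if $\rho\le\rho_\sat$, then $J_{\beta,\rho}$ has exactly one minimiser, and it has $\rho_\infty=0$.
\item[(3)] Coexistence: if $\rho_\sat<\rho\le\bar\rho$, then every minimiser of $J_{\beta,\rho}$ satisfies
\[
\rho_\infty>0\qquad\text{and}\qquad\sum_kk\rho_k\le(1+\e^{-c\beta})\rho_\sat .
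\]
\item[(4)] Bounded clusters: if $\rho\le\bar\rho$ has chemical potential $\mu$, then every minimiser satisfies
\[
(1-kV_R\rho)\,w_k(\mu)\le\rho_k\le\min\big\{w_k(\mu),\ \e^{-c\beta k^{1-1/d}}\big\},\qquad k\ge1.
\]
\end{itemize}
\end{theorem}

By (1), the pressure is not differentiable at $\mu_\sat$: the density jumps from $\rho_\sat$ to at least $\bar\rho$. No assumption on the shape of the ground states of $v$ is needed, nor any H\"older continuity.

The theorem strengthens the limit law of \cite[Corollary 1.5]{JKM}. There the cut-off $K$ on the cluster size is chosen before $\beta$. Here it may diverge with $N$ while $\beta$ stays fixed. Let $\pi_K$ be the fraction of the particles that lie in clusters of size greater than $K$.

\begin{cor}[Limit law]
In the situation of Theorem~\ref{main}, fix $\beta\ge\bar\beta$ and let $N/|\Lambda|\to\rho\in(0,\bar\rho]$.
\begin{itemize}
\item[(1)] If $\rho\le\rho_\sat$, then for each $\eps>0$ there is $K$ with $\mathbb P^{(N)}_{\beta,\Lambda}(\pi_K\le\eps)\to1$.
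\item[(2)] If $\rho>\rho_\sat$, then there are $a>0$ and $K_N\to\infty$ with $\mathbb P^{(N)}_{\beta,\Lambda}(\pi_{K_N}\ge a)\to1$. This holds for any $a<1-(1+\e^{-c\beta})\rho_\sat/\rho$.
\end{itemize}
\end{cor}

\begin{proof}
By the large deviations principle, the cluster size distribution concentrates near the compact set of minimisers. This gives (1). By Theorem~\ref{main}(4), $\rho_\infty$ is continuous on that set, so in case (2) its minimum is positive. If $a\rho$ is below this minimum, then $\mathbb P^{(N)}_{\beta,\Lambda}(\pi_K\ge a)\to1$ for each fixed $K$. A diagonal argument gives $K_N$.
\end{proof}

\subsection{Tails of arbitrary length}\label{s13}
For a fixed chemical potential $\mu<e_\infty$ there is no percolation at low temperature \cite{J16}. Our second result shows that $e_\infty$ is the correct threshold under (V) alone.

\begin{theorem}[Threshold in the chemical potential]\label{general}
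Let $d\ge2$, assume \textup{(V)}, and let $R>b$ and $e_\infty<\mu_1<\mu_2$. There are $\bar\beta,c>0$ with the following property. If $\beta\ge\bar\beta$ and $\rho$ has a chemical potential in $[\mu_1,\mu_2]$, then every minimiser of $J_{\beta,\rho}$ satisfies
\[
\rho_\infty\ge c\qquad\text{and}\qquad\rho_k\le\e^{-c\beta k^{1-1/d}}\quad(k\ge1).
\]
\end{theorem}

\subsection{Remarks on related work and open problems}\label{s14}
Jansen and K\"onig \cite{JK} refined \cite{JKM} by comparing the system with an ideal mixture of clusters. Their bounds on minimisers in the region $\nu<\nu^*$ rest on unproved hypotheses about the cluster free energies. Jansen \cite{J12,J16} excluded a phase transition and percolation for $\rho\le\e^{-\beta(\nu^*+\eps)}$ and large $\beta$, and formulated the conjecture that the thresholds are governed by $\nu^*$ and $e_\infty$. Percolation at sufficiently high chemical potential or density is proved in \cite{PY,St,J16}. These results do not give unbounded clusters at small densities.

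Phase transitions in the continuum are known for the Widom--Rowlinson model \cite{Ru71}, for a Kac attraction with a four-body repulsion \cite{LMP}, and for saturated many-body interactions \cite{DR}. For potentials of the form \eqref{kac}, Lebowitz and Penrose \cite{LP} obtained the transition in the limit $b\to\infty$. He, Jauslin, Lebowitz and Peled \cite{HJLP} reached finite $b$, throughout the mean-field coexistence region, for a modified interaction that depends on a fixed grid of boxes. Two recent preprints \cite{OAI} construct special radial pair potentials of infinite range with a transition. To our knowledge, Theorem~\ref{main}(1) is the first proof of a first-order transition for one species of particles in $\R^d$ with a radial pair potential of finite range.

The proof uses several known ideas. The coarse-graining comes from the theory of Kac potentials \cite{LP,Pr}, and the form of Proposition~\ref{PS} from Pirogov--Sinai theory \cite{Za}. We also use De Giorgi's device for choosing a good layer, the Poisson description of clusters \cite{Mu}, and the exchange of two copies from disagreement percolation \cite{vdB}. Translating the inside of a contour was used for hard disks in \cite{Ar}.

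The main new step is Lemma~\ref{leaves}. It bounds the surface term of a partition function without any knowledge of the correlations in the dense phase. It combines Matheron's dead leaves construction (see \cite{BGR}) with the argument behind Shearer's entropy inequality \cite{CGFS}.

We do not prove the conclusions of Theorem~\ref{main} under (V) alone. For the truncated Lennard--Jones potential without an added tail we obtain only Theorem~\ref{general}. The long tail is needed to make gluing two pieces of dense phase much cheaper than creating a free surface. We also make no claim that the dense phase is crystalline, or that a single cluster has size of order $N$.

Section~\ref{s2} contains the energy estimates, and Section~\ref{s3} derives a Peierls bound from them. Section~\ref{s4} draws the consequences for minimisers. The theorems are proved in Section~\ref{s5}, and a lattice lemma in the Appendix.

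\section{Bounds for the energy}\label{s2}

In Sections~\ref{s2} and~\ref{s3} we assume (K). Positive constants $c,C$ depend only on $d,v_0,\varphi,\alpha,\bar\rho$. The symbol $o(\cdot)$ refers to $b\to\infty$ and is uniform in all other variables. Only configurations of finite energy are considered.

\subsection{Strategy and notation}
We divide space into cubes of side $b$, most of which will be dense or empty. An interface between the two kinds costs energy of order $b^d$ per cube. Joining two dense regions costs only $o(b^d)$ per cube. We use the second fact to bound the partition function of a region of any shape by its volume term, up to a small surface error. The first fact then pays for this error.

A \emph{site} is a cube $b(i+[0,1)^d)$, identified with $i\in\Z^d$. Distances between sites are $\ell^\infty$-distances in $\Z^d$. Sites at distance one are \emph{adjacent}, and $j\simeq i$ means equal or adjacent. A set $\Omega$ of sites is identified with its union. It has $\#\Omega$ elements and volume $|\Omega|$, and $\partial\Omega$ consists of its sites that have a neighbour outside $\Omega$. We often use that at most $C^k$ sets of $k$ sites contain a given site and are linked by steps of bounded length.

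Each site is cut into congruent \emph{cells} of side $\ell\in[\sqrt b,2\sqrt b]$. Each cell is cut into congruent \emph{unit cubes}, with side in $[1,2]$. The \emph{skin} is the union of the two outermost layers of unit cubes of all cells.

For a configuration $X$, let $X_i$ be its part in site $i$. Let $u$ be the function that equals the particle density of $X$ on each cell. Let $q(X)$ be the sum of the squared particle numbers of the unit cubes, and $q_i:=q(X_i)$. By the Cauchy--Schwarz inequality, $b^{-d}(\#X_i)^2\le\int_iu^2\le q_i$; also $\#X_i\le q_i$.

We write $U^+$ for the energy built from $\max(v_0,0)$, and $U_0(X|Y)$ for the $v_0$-interaction of $X$ with $Y$. Configurations are identified with counting measures, and $\langle\xi,\eta\rangle:=\iint\varphi_b(x-y)\,\xi(\dd x)\eta(\dd y)$. Put
\[
H(X):=U(X)-\mu\#X,\qquad\text{where}\quad\mu\le\mu_0:=e_\infty+1/b .
\]
Repeat a configuration from \eqref{m} with period $\ell+1$. As $b\to\infty$, its energy per particle tends to the bracket in \eqref{m}. Therefore
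\begin{equation}\label{mu0}
\mu_0\le m(\alpha)+o(1)<0 .
\end{equation}

\subsection{Crowded sites}

\begin{lemma}\label{rep}
For each $\theta>0$ there is $C_\theta$ such that, for every union $A$ of unit cubes and every $X\subset A$,
\[
q(X)\le\theta U^+(X)+C_\theta\min\{\#X,|A|\}.
\]
\end{lemma}

\begin{proof}
Cut each unit cube into $k^d$ congruent pieces. For large $k$, two particles in the same piece have $v_0\ge2k^d/\theta$. There are at least $\frac12(k^{-d}q(X)-\#X)$ such pairs. Hence $q\le\theta U^++k^d\#X$. For the other bound, apply this with $\theta/2$ and use $2C\#X\le q+C^2|A|$.
\end{proof}

The \emph{attraction} $U^+-U$ is a sum of nonnegative pair terms. Since $v_0$ is bounded below and $\varphi_b\le Cb^{-d}$,
\begin{equation}\label{attr}
U^+(X)-U(X)\le Cq(X).
\end{equation}
Together with Lemma~\ref{rep} this gives
\begin{equation}\label{stab}
U(X)\ge q(X)-C\#X,\qquad U(X)\ge\tfrac12U^+(X)-C|A|.
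\end{equation}
A site is \emph{crowded} if $U^+(X_i)>K_0b^d$, with $K_0$ from the next lemma.

\begin{lemma}\label{crowd}
There is a constant $K_0$ with the following property. Let $T$ be a set of crowded sites, none of which has a crowded neighbour outside $T$. Then emptying $T$ lowers $H$ by at least $\sum_{i\in T}(q_i+b^d)$.
\end{lemma}

\begin{proof}
By \eqref{attr}, the decrease is at least $\sum_{i\in T}(U^+(X_i)-C\sum_{j\simeq i}q_j)$. A neighbour $j\notin T$ of $i\in T$ has $U^+(X_j)\le U^+(X_i)$. So Lemma~\ref{rep} gives
\[
\sum_{i\in T}\sum_{j\simeq i}q_j\le3^d\sum_{i\in T}\big(2\theta U^+(X_i)+C_\theta b^d\big).
\]
Choose $\theta$ small and then $K_0$ large.
\end{proof}

If $i$ is not crowded, Lemma~\ref{rep} and the uniform continuity of $\varphi$ give
\begin{equation}\label{tame}
q_i\le Cb^d,\qquad q(X_i\cap\text{skin})=o(b^d),\qquad\|\varphi_b*(X_i-u\1_i)\|_\infty=o(1).
\end{equation}

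\subsection{The cost of defects}
Fix $u_2\in(\bar\rho,\rho_+)$. Then fix $u_1\in(0,u_2)$ with $3^d\alpha\|\varphi\|_\infty u_1\le\frac12(m(0)-m(\alpha))$. A site that is not crowded is called
\begin{itemize}
\item \emph{loaded} if $\#X_i\ge u_1b^d$;
\item \emph{dense} if $\#X_i\ge u_2b^d$ and each of its $(2d)^d$ congruent subcubes contains a particle.
\end{itemize}
All particles in two adjacent dense sites belong to one cluster. A site that is neither crowded nor dense has mean density below $u_2$, or has an empty subcube. It therefore satisfies
\begin{equation}\label{nondense}
\int_i(u-\rho_+)^2\ge cb^d .
\end{equation}

Let $\Omega$ be a finite set of sites and $X\subset\Omega$. A \emph{defect} is a non-dense site of $\Omega$ that is occupied or has a dense neighbour. It is \emph{heavy} if it has a dense neighbour. A site that is not a defect is dense (\emph{type} $+$) or empty (\emph{type} $-$). Two adjacent sites that are not defects have the same type.

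We call $X$ \emph{admissible in} $\Omega$ if $\partial\Omega$ contains no defect. Let $\mathcal D$ be the set of dense sites, and put
\[
H_\Omega(X):=H(X)+\alpha\rho_+\sum_{i\in\mathcal D}\big\langle\tfrac12\rho_+\1_i-X_i,\ \1_{\Omega^c}\big\rangle .
\]
Thus dense boundary sites see a uniform background of density $\rho_+$ outside $\Omega$.

\begin{lemma}[Peierls condition]\label{peierls}
If $X$ is admissible in $\Omega$ and has $h$ heavy defects, then
\[
H_\Omega(X)\ge c_1\Big(b^dh+\int_{\mathcal D}(u-\rho_+)^2+\#\{\text{\rm defects}\}+\sum_{i\text{ \rm crowded}}q_i\Big)-o(b^d)\,\#\mathcal D,
\]
with a constant $c_1>0$.
\end{lemma}

\begin{proof}
Emptying the crowded sites preserves admissibility, $\mathcal D$ and $h$. By Lemma~\ref{crowd} we may thus assume that no site is crowded.

\emph{Step 1: one cell.} Let $Y$ be the configuration in a cell, with density $u$. Definition \eqref{m}, applied with $\alpha+t$, and (K)(3) give for small $|t|$
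\[
\ell^{-d}U_0(Y)-m(\alpha)u-\tfrac\alpha2u^2\ge u\big(\tfrac t2(u-\rho_+)-Ct^2\big)-Cu^2/\ell .
\]
Take $t$ to be a small multiple of $\operatorname{sgn}(u-\rho_+)\min\{|u-\rho_+|,1\}$. With $\Delta(u):=\dist(u,\{0,\rho_+\})$ we obtain
\begin{equation}\label{cell}
\ell^{-d}U_0(Y)-m(\alpha)u\ge\tfrac\alpha2u^2+c\Delta(u)^2-Cu^2/\ell .
\end{equation}

\emph{Step 2: dilute particles.} Let $\mathcal N$ be the set of sites of $\Omega$ equal or adjacent to a loaded site. Put $X':=X\cap\mathcal N$ and $X'':=X\setminus X'$. We have $U_0(X'')\ge m(0)\#X''$. The tail interaction of a particle of $X''$ with all other particles is at least $-3^d\alpha\|\varphi\|_\infty u_1$. Only particles in the skin interact through $v_0$ across the faces of cells. So \eqref{mu0}, \eqref{attr} and \eqref{tame} yield
\[
H_\Omega(X)\ge H_\Omega(X')+c\#X''-o(b^d)\#\mathcal N .
\]

\emph{Step 3: coarse-graining.} Put $\tilde u:=u\1_{\mathcal N}$. In $H_\Omega(X')$, drop the $v_0$-interactions between different cells, and replace $X'$ by $\tilde u$ in all brackets. By \eqref{mu0}, \eqref{tame} and \eqref{cell},
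\[
H_\Omega(X')\ge c\int\Delta(\tilde u)^2+\frac\alpha2\int\tilde u^2-\frac\alpha2\langle\tilde u,\tilde u\rangle+\alpha\rho_+\big\langle(\tfrac12\rho_+-\tilde u)\1_{\mathcal D},\1_{\Omega^c}\big\rangle-o(b^d)\#\mathcal N .
\]
Write $\mathcal I(A):=\iint_{A\times A}\varphi_b(x-y)(\tilde u(x)-\tilde u(y))^2\,\dd x\,\dd y$. Then
\[
\int\tilde u^2-\langle\tilde u,\tilde u\rangle=\tfrac12\mathcal I(\Omega)+\langle\tilde u^2,\1_{\Omega^c}\rangle .
\]
The terms containing $\Omega^c$ add up to at least $\frac\alpha2\langle(\tilde u-\rho_+)^2\1_{\mathcal D},\1_{\Omega^c}\rangle\ge0$. Hence
\[
H_\Omega(X')\ge c\Big(\int_\Omega\Delta(\tilde u)^2+\mathcal I(\Omega)\Big)-o(b^d)\#\mathcal N .
\]

\emph{Step 4: localisation.} Every $i\in\mathcal N$ lies in a cube $Q\subset\Omega$ of side $b$ or $3b$ that contains a loaded site. If $i$ is loaded, take $Q=i$. Otherwise $i$ has a loaded neighbour $j$, and one of $i,j$ is a defect; take that defect together with its neighbours.

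Divide $Q$ into boundedly many congruent pieces, so small that $\varphi_b\ge cb^{-d}$ between equal or touching pieces. Comparing the means of touching pieces gives $\int_Q(\tilde u-\bar u)^2\le C\mathcal I(Q)$, where $\bar u$ is the mean of $\tilde u$ on $Q$. Since $\Delta$ is $1$-Lipschitz,
\[
\min\Big\{\int_Q\tilde u^2,\ \int_Q(\tilde u-\rho_+)^2\Big\}=\int_Q(\tilde u-\bar u)^2+|Q|\Delta(\bar u)^2\le C\Big(\int_Q\Delta(\tilde u)^2+\mathcal I(Q)\Big).
\]
The loaded site gives $\int_Q\tilde u^2\ge u_1^2b^d$, whence $\int_Q(\tilde u-\rho_+)^2\le C\int_Q\tilde u^2$. The cubes $Q$ have bounded overlap. Altogether,
\[
H_\Omega(X)\ge c\int_{\mathcal N}(u-\rho_+)^2+c\#X''-o(b^d)\#\mathcal N .
\]
By \eqref{nondense}, each non-dense site of $\mathcal N$ contributes at least $cb^d$, even after its error term is subtracted. This covers all heavy defects. Each defect outside $\mathcal N$ contains a particle of $X''$.
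\end{proof}

\subsection{Cutting out contours}
Let $M$ be an odd constant, fixed in the next proof. Link two defects if their distance is at most $M+1$. The resulting classes are the \emph{contours}.

For $s\colon\partial\Omega\to\{+,-\}$, let $\mathcal X(\Omega,s)$ be the set of admissible configurations whose boundary sites have the types $s$. Put
\[
B(\Omega,s):=\kappa\big(b^d\,\#\{s=+\}+\#\{s=-\}\big).
\]
For $S\subset\Omega$, let $\Gamma_t$ be the set of sites that can be reached from $S$ by a path in $\Omega$ of at most $t$ steps.

\begin{lemma}[Cutting]\label{cut}
There are constants $M,\kappa,\tau>0$ such that the following holds for large $b$. Let $X\in\mathcal X(\Omega,s)$, and let $S$ be a union of contours of $X$. Then there is $t\in\{1,\dots,M\}$ such that, with $\Omega':=\Omega\setminus\Gamma_t$, the configuration $X':=X\cap\Omega'$ belongs to some $\mathcal X(\Omega',s')$, and
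\[
H_\Omega(X)+B(\Omega,s)\ge H_{\Omega'}(X')+B(\Omega',s')+2\tau\#S .
\]
\end{lemma}

\begin{proof}
All defects in $\Gamma_{M+1}$ belong to $S$. Let $h$ be the number of heavy ones. On a path from $S$ to a dense site, the last non-dense site is a heavy defect. So, for $t\le M+1$, the set $\Gamma_t$ has at most $(2t+1)^dh$ dense sites. By \eqref{tame},
\[
G_t:=b^dh+\int_{\mathcal D\cap\Gamma_t}(u-\rho_+)^2\qquad\text{satisfies}\qquad b^dh\le G_t\le C(2t+1)^db^dh .
\]
Choose $M$ so large that $(1+c_1/\alpha)^{(M+1)/2}>C(2M+3)^d$. Then some odd $t\le M$ satisfies
\begin{equation}\label{slice}
G_{t+1}-G_{t-1}\le(c_1/\alpha)\,G_t .
\end{equation}

Put $\Gamma:=\Gamma_t$. There is no defect in $\Gamma_{t+1}\setminus\Gamma_{t-1}$. Therefore $X'$ is admissible in $\Omega'$, and $X\cap\Gamma$ is admissible in $\Gamma$, with defect set $S$ and $h$ heavy defects. Adjacent sites $i\in\Gamma$ and $j\in\Omega'$ are both dense or both empty. With $\xi_i:=X_i-\rho_+\1_i$, expanding the brackets gives the identity
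\[
H_\Omega(X)=H_{\Omega'}(X')+H_\Gamma(X\cap\Gamma)+\sum_{i,j}\big(U_0(X_i|X_j)-\alpha\langle\xi_i,\xi_j\rangle\big),
\]
where the sum runs over these pairs of dense sites. By \eqref{tame} and $2\langle f,g\rangle\le\|f\|_2^2+\|g\|_2^2$, the sum is at least $-\frac\alpha2(G_{t+1}-G_{t-1})-o(b^d)h$. Lemma~\ref{peierls} for $\Gamma$ and \eqref{slice} now give
\[
H_\Omega(X)-H_{\Omega'}(X')\ge\tfrac12c_1G_t+c_1\#S-o(b^d)h\ge\tfrac14c_1b^dh+c_1\#S .
\]
The new boundary sites lie in $\Gamma_{t+1}$. Hence $B(\Omega',s')-B(\Omega,s)\le\kappa(2M+3)^d(b^dh+\#S)$. Take $\kappa:=\frac14c_1(2M+3)^{-d}$ and $\tau:=c_1/4$.
\end{proof}

\section{Proof of the Peierls bound}\label{s3}

Let $\dd X$ denote the measure $\sum_N\frac1{N!}\dd x_1\cdots\dd x_N$. The configurations in a set $A$ have total mass $\e^{|A|}$. For cubes $\Lambda$, the partition function $\Xi_\Lambda:=\int_{X\subset\Lambda}\e^{-\beta H(X)}\dd X$ satisfies $|\Lambda|^{-1}\log\Xi_\Lambda\to\beta p$, where $p=p(\mu)\ge0$ \cite[Section 3.4]{Ru}. Put
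\[
Z(\Omega,s):=\int_{\mathcal X(\Omega,s)}\e^{-\beta H_\Omega(X)}\,\dd X,\qquad\bar Z(\Omega,s):=\e^{\beta p|\Omega|+\beta B(\Omega,s)} .
\]
Let $Z(\Omega,s;S)$ be the part of $Z(\Omega,s)$ that comes from configurations in which $S$ is a union of contours.

\begin{prop}[Peierls bound]\label{PS}
For large $b$ there is $\bar\beta$ such that, for all $\beta\ge\bar\beta$, all $\mu\le\mu_0$ and all $\Omega,s,S$,
\[
Z(\Omega,s)\le\bar Z(\Omega,s),\qquad Z(\Omega,s;S)\le\e^{-\tau\beta\#S}\,\bar Z(\Omega,s).
\]
\end{prop}

We first treat configurations that are almost of one type, and then argue by induction.

\subsection{Almost pure regions: dead leaves}

\begin{lemma}\label{leaves}
For large $b$ there are $\zeta,\bar\beta>0$ such that the following holds for $\beta\ge\bar\beta$ and $\mu\le\mu_0$. Let $\Omega\ne\emptyset$, and let $s$ be constant. Then the configurations in which at most $\zeta\#\Omega$ sites are not of type $s$ contribute at most $\frac12\bar Z(\Omega,s)$ to $Z(\Omega,s)$.
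\end{lemma}

\begin{proof}
Configurations with $H_\Omega>|\Omega|/\beta$ contribute at most $1$. Let $\mathcal A$ be the set of the remaining ones, and let $Z_{\mathcal A}$ be its contribution, which we may assume positive. Let $P$ be the probability measure $Z_{\mathcal A}^{-1}\1_{\mathcal A}\e^{-\beta H_\Omega}\dd X$. Write $I(\cdot)$ for relative entropy with respect to the Poisson process of intensity one. Then
\begin{equation}\label{var}
\log Z_{\mathcal A}=|\Omega|-\beta\,\E_PH_\Omega-I(P).
\end{equation}
We build a trial state for $\Xi_\Lambda$ from overlapping copies of $P$. Put $n:=\#\Omega$ and $\rho_-:=0$.

\emph{Step 1: a local form of the energy.} Let $\xi_i:=X_i-\rho_s\1_i$, and define
\begin{align*}
\Phi(X_i)&:=U_0(X_i)-\big(\mu+\alpha\rho_s-\tfrac\alpha2\varphi_b(0)\big)\#X_i+\tfrac\alpha2\rho_s^2b^d-\tfrac\alpha2\langle\xi_i,\xi_i\rangle,\\
\Psi(X_i,X_j)&:=U_0(X_i|X_j)-\alpha\langle\xi_i,\xi_j\rangle .
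\end{align*}
For every finite set $A$ of sites and every $X\subset A$,
\begin{equation}\label{local}
\sum_{i\in A}\Phi(X_i)+\sum_{\{i,j\}\subset A\text{ adjacent}}\Psi(X_i,X_j)=H(X)+\alpha\rho_s\big\langle\tfrac12\rho_s\1_A-X,\1_{A^c}\big\rangle .
\end{equation}
For $A=\Omega$ and $X\in\mathcal A$ this equals $H_\Omega(X)$. Thus $H_\Omega=\sum_{k\in\Omega}F_k$, where $F_k$ is $\Phi(X_k)$ plus half of the terms $\Psi$ that involve $k$.

\emph{Step 2: local errors.} If $s=-$, put $g_i:=q_i$. If $s=+$, put
\[
g_i:=\int_i|u-\rho_+|+\eps b^d\quad\text{for dense }i,\qquad g_i:=q_i+b^d\quad\text{otherwise.}
\]
Here $\eps=\eps(b)\to0$ is chosen to dominate the two $o(1)$ factors in \eqref{tame}.

To \emph{trim} a site means to delete the particles in its outermost layer of unit cubes. A trimmed site has no $v_0$-interaction with other sites. With $g_i$ always computed before trimming, the following bounds hold both before and after trimming:
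\[
q(X_i\cap\text{skin})\le g_i,\qquad\|\varphi_b*\xi_i\|_\infty\le Cb^{-d}g_i,\qquad|\langle\xi_i,\xi_j\rangle|\le C(g_i+g_j).
\]
The third follows from the second if one of the sites is not crowded, and from $(\#X_i)^2\le b^dq_i$ otherwise. Together with \eqref{attr} and $\mu\le0$, they imply:
\begin{itemize}
\item[(a)] $\Psi(X_i,X_j)\ge-C(g_i+g_j)$.
\item[(b)] Trimming raises $\Phi(X_i)$ by at most $Cg_i$, and $\Psi(X_i,X_j)$ by at most $C(g_i+g_j)$.
\item[(c)] If $i$ is not crowded and $j$ is trimmed, then $\Psi\le Cg_j$ for this pair, whether or not $i$ is trimmed.
\end{itemize}
On $\mathcal A$, Lemma~\ref{peierls} bounds $\int_{\mathcal D}(u-\rho_+)^2+\sum_{\text{crowded}}q_i$ by $C|\Omega|/\beta+o(b^d)\#\mathcal D$. If $s=-$, then $\#\mathcal D\le\zeta n$. By \eqref{tame} and the Cauchy--Schwarz inequality, $\sum_kg_k\le n\bar g$ on $\mathcal A$, where
\begin{equation}\label{gbar}
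\bar g=\begin{cases}\big(C\zeta+C\beta^{-1/2}+o(1)\big)b^d&\text{if }s=+,\\ C(\zeta+\beta^{-1})b^d&\text{if }s=-.\end{cases}
\end{equation}
Put $D_k:=\sum_{k'\in\Omega,\,k'\simeq k}g_{k'}$.

\emph{Step 3: the trial state.} Let $\Lambda$ be a large cube of sites. Let $a_1,a_2,\dots$ be independent and uniform on the set of $a\in\Z^d$ for which $\Omega+a$ meets $\Lambda$. The $l$th \emph{leaf} is $\Omega+a_l$. It carries the translate of a configuration $X^l$ with law $P$. The $X^l$ are independent of each other and of the translations.

Each site $j\in\Lambda$ takes its content from the first leaf that covers it. Let $l(j)$ be the index of this leaf. The position $k(j):=j-a_{l(j)}$ is uniform on $\Omega$. Trim $j$ if $j\in\partial\Lambda$, or if $l(i)<l(j)$ for some neighbour $i\in\Lambda$. Call the resulting configuration $Y$.

For adjacent $i,j\in\Lambda$, the event $l(i)<l(j)$ says that the first leaf covering $i$ or $j$ does not cover $j$. At least $n$ translations cover $i$ or $j$, and at most $\#\partial\Omega$ of them miss $j$. The subsequent translations are independent of this event. Therefore
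\begin{equation}\label{fresh}
\begin{gathered}
\text{the event }l(i)<l(j)\text{ has probability at most }\#\partial\Omega/n,\\
\text{and, given this event, }k(j)\text{ is uniform on }\Omega .
\end{gathered}
\end{equation}

\emph{Step 4: its energy.} The left-hand side of \eqref{local} for $Y$ and $A=\Lambda$ is at most
\begin{equation}\label{patch}
\sum_{j\in\Lambda}F_{k(j)}(X^{l(j)})+C\sum_{j\text{ trimmed}}D_{k(j)}(X^{l(j)}).
\end{equation}
Indeed, it differs from the first sum in three ways.
\begin{itemize}
\item That sum contains half of the interaction of $j$ with those neighbours in its own leaf that are hidden by an earlier leaf or lie outside $\Lambda$. Then $j$ is trimmed, and (a) applies.
\item Trimming changes the terms within one leaf. This is covered by (b).
\item There are new terms for adjacent $i,j$ with $l(i)<l(j)$. Then $j$ is trimmed. Also $i$ is a boundary site of its leaf, so it is not crowded, and (c) applies.
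\end{itemize}
By \eqref{local}, \eqref{fresh} and \eqref{patch}, as $\Lambda$ grows,
\begin{equation}\label{energy}
\E H(Y)\le\frac{\#\Lambda}n\big(\E_PH_\Omega+C\bar g\,\#\partial\Omega\big)+O(\#\partial\Lambda).
\end{equation}

\emph{Step 5: its entropy.} Order the sites of $\Omega$. Let $\iota_k$ be the mean relative entropy of the law of $X_k$ under $P$, conditioned on all earlier sites. The chain rule gives $I(P)=\sum_k\iota_k$. By convexity, conditioning on fewer sites can only lower the mean relative entropy. So the marginal of $P$ on any $A\subset\Omega$ has relative entropy at most $\sum_{k\in A}\iota_k$.

Given the translations, the untrimmed configuration has a product of such marginals as its law. Trimming passes to a further marginal, and then adds the volume of the emptied layers to the relative entropy. Hence the conditional law of $Y$ has relative entropy at most $\sum_j\iota_{k(j)}+b^d\#\{\text{trimmed sites}\}$. By \eqref{fresh}, the mean of this quantity is at most
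\begin{equation}\label{entropy}
\frac{\#\Lambda}n\big(I(P)+Cb^d\#\partial\Omega\big)+O(\#\partial\Lambda).
\end{equation}

\emph{Step 6: conclusion.} Every law $Q$ on configurations in $\Lambda$ satisfies $\log\Xi_\Lambda\ge|\Lambda|-\beta\E_QH-I(Q)$, by Jensen's inequality. Apply this to the conditional law of $Y$, and average over the translations. Insert \eqref{energy}, \eqref{entropy} and \eqref{var}, and let $\Lambda$ grow. This gives
\[
\log Z_{\mathcal A}\le\beta p|\Omega|+C(\beta\bar g+b^d)\,\#\partial\Omega .
\]
Choose $b$ large, then $\zeta$ small, then $\beta$ large. By \eqref{gbar}, the last term is then at most $\frac12\beta B(\Omega,s)$. Since $B(\Omega,s)\ge\kappa$, we get $1+Z_{\mathcal A}\le\frac12\bar Z(\Omega,s)$ for large $\beta$.
\end{proof}

\subsection{Proof of Proposition~\ref{PS}: induction on the volume}
From now on $b$ and $\zeta$ are fixed, and constants may depend on them. The proposition is trivial for $\Omega=\emptyset$. Suppose that it holds for all sets with fewer sites than $\Omega$.

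Let $S\neq\emptyset$, and apply Lemma~\ref{cut}. There are at most $M2^{C\#S}$ choices of $(t,s')$. Integrating over $X\cap\Gamma_t$ gives a factor of at most $\e^{C\#S}$. The induction hypothesis for $\Omega'$ and $p\ge0$ yield, for large $\beta$,
\begin{equation}\label{withS}
Z(\Omega,s;S)\le\e^{(C-2\tau\beta)\#S}\bar Z(\Omega,s)\le\e^{-\tau\beta\#S}\bar Z(\Omega,s).
\end{equation}
It remains to bound $Z(\Omega,s)$. Both $Z$ and $\bar Z$ factorise over the components of $\Omega$, so we may assume that $\Omega$ is connected.

Let $\bx(\gamma)$ be the smallest rectangular box of sites that contains a set $\gamma$. For a contour it has at most $(C\#\gamma)^d$ sites. We claim that all sites of $\Omega$ outside the boxes of the contours have the same type.

To see this, let $E(\gamma)$ be the set of edges that join a site of the contour $\gamma$ to a dense site. If a triangle contains such an edge, its third vertex lies in $\Omega$, and is dense or belongs to $\gamma$. So the triangle contains exactly two edges of $E(\gamma)$. By Lemma~\ref{top}(a), $E(\gamma)$ is the set of edges along which some function $\chi\colon\Z^d\to\{0,1\}$ changes. Since $d\ge2$, the complement of $\bx(\gamma)$ is connected, and $\chi$ is constant there. Hence a path in $\Omega$ between two sites outside all boxes uses an even number of edges of each $E(\gamma)$. Every edge of $\Omega$ between a dense and a non-dense site lies in exactly one $E(\gamma)$, and the claim follows.

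Mark one boundary site of each type that occurs in $s$. Every configuration falls under one of three cases.

\emph{Case 1: the box of some contour contains a marked site.} There are at most $C^k$ possible contours of size $k$ with this property. By \eqref{withS}, this case contributes at most $\bar Z\sum_k(C\e^{-\tau\beta})^k$.

\emph{Case 2: for some $k$, the number $j$ of contours of size $k$ exceeds $\zeta'k^{-d-2}\#\Omega$.} Here $\zeta'$ is a small constant, fixed below. Let $S$ be the union of these contours. Given $j$ and $k$, the number of possible sets $S$ is at most
\[
\frac{(C^k\#\Omega)^j}{j!}\le\big(\e\,C^kk^{d+2}/\zeta'\big)^j\le(C')^{jk}.
\]
This case contributes at most $\bar Z\sum_{j,k\ge1}(C'\e^{-\tau\beta})^{jk}$.

\emph{Case 3: neither of the above.} By the claim, $s$ is constant. The number of sites not of type $s$ is at most $\sum_k(Ck)^d\zeta'k^{-d-2}\#\Omega$, which is at most $\zeta\#\Omega$ for small $\zeta'$. By Lemma~\ref{leaves}, this case contributes at most $\bar Z/2$.

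For large $\beta$, independently of $\Omega$, Cases 1 and 2 together contribute at most $\bar Z/2$. This completes the induction.\qed

\section{Properties of the minimisers}\label{s4}

In this section constants may depend on $b$ and $R$, but not on $\beta$ or $\mu$. The symbol $o(\cdot)$ now refers to $|\Lambda|\to\infty$, along cubes made of sites. Let $\G$ be the grand-canonical measure $\Xi_\Lambda^{-1}\e^{-\beta H}\dd X$. A sequence of events is \emph{negligible} if its probability decays exponentially in $|\Lambda|$.

A \emph{state at} $\mu$ is a pair $(\rho,\brho)$ such that $\mu$ is a chemical potential for $\rho$, and $\brho$ minimises $J_{\beta,\rho}$. For a state, $\G(\#X=\lfloor\rho|\Lambda|\rfloor)=\e^{-o(|\Lambda|)}$. The large deviations lower bound and a diagonal argument therefore give events $\mathcal E_\Lambda$ such that
\begin{equation}\label{events}
\G(\mathcal E_\Lambda)=\e^{-o(|\Lambda|)},\qquad\frac{\#X}{|\Lambda|}\to\rho\ \text{ and }\ \frac{N_k}{|\Lambda|}\to\rho_k\ \text{ uniformly on }\mathcal E_\Lambda,\text{ for each }k.
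\end{equation}
For large $\Lambda$, finitely many negligible events cannot cover $\mathcal E_\Lambda$. The same holds for products of two such events under $\G\otimes\G$.

\subsection{Comparison with the ideal mixture}
The next lemma needs only (V), and holds for all $\beta$ and $\mu$. The \emph{weight} $w(\mathcal K)$ of a translation-invariant class $\mathcal K$ of $k$-clusters is defined like $w_k(\mu)$, with the integral restricted to $\mathcal K$.

\begin{lemma}\label{ideal}
For $\eta>0$, the event that more than $(w(\mathcal K)+\eta)|\Lambda|$ clusters belong to $\mathcal K$ is negligible. Every state at $\mu$ satisfies $(1-kV_R\rho)w_k(\mu)\le\rho_k\le w_k(\mu)$.
\end{lemma}

\begin{proof}
Let $N_{\mathcal K}$ count the clusters in $\mathcal K$. Removing $j$ of them shows that the $j$th factorial moment of $N_{\mathcal K}$ is at most $(w(\mathcal K)|\Lambda|)^j$. So $\E\e^{tN_{\mathcal K}}\le\exp((\e^t-1)w(\mathcal K)|\Lambda|)$ for $t>0$. This gives the first assertion and the upper bound.

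For the lower bound we may assume $kV_R\rho<1$. Let $t>0$ be small. To a configuration in $\mathcal E_\Lambda$ add $j=\lfloor t|\Lambda|\rfloor$ further $k$-clusters, one after another, each at distance greater than $R$ from all particles present. For each shape, the allowed translations have volume at least $(1-kV_R(\rho+tk)-o(1))|\Lambda|$. A resulting configuration arises in at most $((\rho_k+t+o(1))|\Lambda|)^j$ ways. Hence
\[
1\ge\G(\mathcal E_\Lambda)\Big(w_k(\mu)\,\frac{1-kV_R(\rho+tk)-o(1)}{\rho_k+t+o(1)}\Big)^j .
\]
Let $|\Lambda|\to\infty$ and then $t\downarrow0$.
\end{proof}

Call a $k$-cluster \emph{compressed} if it meets fewer than $\theta_0k$ sites. Such a cluster has $q\ge k/(\theta_0b^d)$. By \eqref{stab}, we can fix $\theta_0>0$ so that this implies $H\ge k$; this needs only an upper bound on $\mu$. Then
\begin{equation}\label{compr}
w(\{\text{compressed $k$-clusters}\})\le(C\e^{-\beta})^k .
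\end{equation}

\subsection{Large bounded clusters are rare}
For the rest of this section we assume (K), take $b$ as in Proposition~\ref{PS}, and let $\beta$ be large and $\mu\le\mu_0$. Let $\Omega$ be $\Lambda$ enlarged by two layers of sites. Every $X\subset\Lambda$ lies in $\mathcal X(\Omega,-)$, and $H_\Omega(X)=H(X)$. So, uniformly in $S$,
\begin{equation}\label{weak}
\G(S\text{ is a union of contours})\le\e^{-\tau\beta\#S+o(|\Lambda|)} .
\end{equation}

Put $r:=\lceil R/b\rceil$ and $\lambda:=\max\{M+1,2r+3\}$. Let $X$ have law $\G$, and let $Y$ be either empty or an independent copy of $X$. Link the sites that are defects of $X$ or of $Y$ when their distance is at most $\lambda$. We call the classes \emph{chains}. Let $T_k(A)$ be the total size of those chains of size at least $k$ that meet the set of sites $A$, and put $T_k:=T_k(\Omega)$.

A union $S$ of chains can be written as $S_1\cup S_2$, with $S_1$ a union of contours of $X$, and $S_2$ a union of contours of $Y$. By \eqref{weak}, a given $S$ is thus a union of chains with probability at most $(3\e^{-\tau\beta})^{\#S}\e^{o(|\Lambda|)}$. Summing over families of linked sets that meet $A$ gives, uniformly in $A$,
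\begin{equation}\label{moment}
\E\,\e^{T_k(A)}\le\exp\Big(\#A\sum_{j\ge k}(C\e^{-\tau\beta})^j+o(|\Lambda|)\Big)\le\exp\big(\e^{-\tau\beta k/2}\#A+o(|\Lambda|)\big).
\end{equation}
Since $\#\Omega\le|\Lambda|/2$, for each $k$
\begin{equation}\label{Tk}
\text{the event }T_k>\e^{-\tau\beta k/2}|\Lambda|\text{ is negligible.}
\end{equation}

\begin{lemma}\label{trace}
Let $\mathcal C$ be a connected union of clusters of $X$ and clusters of $Y$. Let $O$ be the set of sites it meets, and $\hat O$ the set of sites within distance $r$ of $O$. For each component $W$ of $\Z^d\setminus\hat O$ there is a chain $\gamma$ that comes within distance $r+1$ of every site of $\partial W$. If $W$ is the infinite component, then $\#\gamma\ge c(\#O)^{1-1/d}$.
\end{lemma}

\begin{proof}
The set $\hat O$ is connected, hence so is $W^c$. By Lemma~\ref{top}(b), $\partial W$ is connected.

A site $j\in\partial W$ has distance $r+1$ from $O$. Let $i\in O$ be a nearest site, and let $i'\notin O$ be the next site on a shortest path from $i$ to $j$. Suppose that $i$ meets one of the clusters of $X$ that make up $\mathcal C$; the case of $Y$ is the same. If $i$ and $i'$ were both dense for $X$, this cluster would meet $i'$. So $i$ or $i'$ is a defect of $X$.

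The defects obtained from adjacent sites $j$ are within distance $2r+3$ of each other. Hence they all belong to one chain.

By the Loomis--Whitney inequality \cite{LW}, in some coordinate direction at least $(\#O)^{1-1/d}$ lattice lines meet $O$. If $W$ is the infinite component, each of these lines meets $\partial W$.
\end{proof}

\begin{prop}\label{tail}
Every state satisfies $\rho_k\le\e^{-c\beta k^{1-1/d}}$ for all $k$.
\end{prop}

\begin{proof}
Compressed clusters are covered by Lemma~\ref{ideal} and \eqref{compr}. By Lemma~\ref{trace}, any other $k$-cluster comes within a bounded distance of a chain of size at least $ck^{1-1/d}$. Distinct clusters are more than $R$ apart, so only boundedly many come near a given site. Now use \eqref{Tk} and \eqref{events}, and absorb the prefactors by taking $\beta$ large.
\end{proof}

\subsection{Uniqueness of the gas}

\begin{prop}\label{unique}
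At each $\mu\le\mu_0$ there is at most one state with $\rho_\infty=0$.
\end{prop}

\begin{proof}
Let $(\rho,\brho)$ and $(\rho',\brho')$ be two such states, with events $\mathcal E_\Lambda$ and $\mathcal E'_\Lambda$. Fix $k$ and a large $n$. Let $X,Y$ be independent with law $\G$. Call a connected component of $X\cup Y$ \emph{short} if its diameter is at most $nR$.

Given $X\cup Y$, the components are split into an $X$-part and a $Y$-part independently, and the law of each splitting is invariant under exchanging the two parts. So the short components contribute to $N_k(X)-N_k(Y)$ a sum of at most $C|\Lambda|$ independent symmetric variables, each bounded by $Cn^d$. By Hoeffding's inequality, the event that this sum exceeds $|\Lambda|/n$ in modulus is negligible.

Now take a cluster of $X$ or $Y$ in a component that is not short. Add clusters of that component to it one at a time, keeping the union connected. Stop on meeting a cluster of size greater than $n$, or when the diameter exceeds $nR$. In the second case the union meets at least $cn$ sites, and Lemma~\ref{trace} applies. So, within distance $Cn$ of the initial cluster, there is a particle of a cluster of size greater than $n$, or a site of a chain of size at least $c\sqrt n$.

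On $\mathcal E_\Lambda\times\mathcal E'_\Lambda$, the clusters of size greater than $n$ contain $(\sum_{l>n}l(\rho_l+\rho'_l)+o(1))|\Lambda|$ particles, because $\rho_\infty=\rho'_\infty=0$. With \eqref{Tk} we conclude that
\[
|\rho_k-\rho_k'|\le\frac1n+Cn^d\Big(\sum_{l>n}l(\rho_l+\rho'_l)+\e^{-c\beta\sqrt n}\Big).
\]
By Proposition~\ref{tail}, the right-hand side vanishes as $n\to\infty$. Thus $\brho=\brho'$, and hence $\rho=\rho'$.
\end{proof}

\subsection{Unbounded clusters force phase separation}

\begin{prop}\label{sep}
If a state at $\mu\le\mu_0$ has $\rho\le\bar\rho$ and $\rho_\infty>0$, then $p'_-(\mu)<\rho$ and $p'_+(\mu)>\bar\rho$.
\end{prop}

\begin{proof}
Take $Y=\emptyset$. Let $n$ be large, and cover $\Lambda$ by a grid of \emph{blocks} with $n^2$ sites per side. There are at most $n^{-2d}|\Lambda|$ blocks. We always let $|\Lambda|\to\infty$ before $n\to\infty$.

The event $H>2|\Lambda|$ is negligible, since $\Xi_\Lambda\ge1$. By \eqref{stab} and Lemma~\ref{rep}, we may thus assume
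\begin{equation}\label{apriori}
U^+(X)+q(X)\le C|\Lambda| .
\end{equation}

\emph{Step 1: densities in unions of blocks.} Let $\eta>0$. We show that for large $n$, outside a negligible event, every union $A$ of blocks satisfies
\begin{equation}\label{blocks}
p'_-(\mu)|A|-\eta|\Lambda|\le\#(X\cap A)\le p'_+(\mu)|A|+\eta|\Lambda| .
\end{equation}
Different blocks interact only through their boundary sites, which have total volume $O(n^{-2}|\Lambda|)$. By \eqref{attr}, Lemma~\ref{rep} and \eqref{apriori}, the attraction between blocks is at most $\eps_n|\Lambda|$, with $\eps_n\to0$. Factorising over the blocks gives, for fixed $t\in\R$,
\[
\E\big[\e^{\beta t\#(X\cap A)};\ \eqref{apriori}\big]\le\exp\big(\beta(p(\mu+t)-p(\mu))|A|+\eps_n'|\Lambda|\big),\qquad\eps'_n\to0 .
\]
Take $t$ of either sign, so small that the difference quotient of $p$ is within $\eta/2$ of $p'_\pm(\mu)$. Markov's inequality and a union bound over the at most $2^{n^{-2d}|\Lambda|}$ sets $A$ prove \eqref{blocks}.

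Let $A^\lambda$ be the set of sites within distance $\lambda$ of $A$. The same union bound and \eqref{moment} show that, outside a negligible event,
\begin{equation}\label{small}
T_k(A^\lambda)\le C\e^{-\tau\beta k/2}\#A+n^{-2d}|\Lambda|\qquad\text{for all }k<n\text{ and all }A .
\end{equation}

\emph{Step 2: the condensate has positive volume.} Take $X\in\mathcal E_\Lambda$ that satisfies \eqref{apriori}--\eqref{small} and $T_n\le\e^{-\tau\beta n/2}|\Lambda|$. Call a cluster \emph{long} if its diameter exceeds $n^2$.

A cluster of size $l$ that is not long has $q\ge cl^2n^{-2d}$. By \eqref{apriori}, such clusters with $l>k$ contain at most $Cn^{2d}|\Lambda|/k$ particles. Taking $k$ large, we see that the long clusters contain at least $\rho_\infty|\Lambda|/2$ particles.

Call a block \emph{clean} if no chain of size at least $n$ comes within distance $\lambda$ of it. The other blocks have total volume at most $Cn^{2d}\e^{-\tau\beta n/2}|\Lambda|$. Let $A$ be the union of the clean blocks that meet a long cluster. By \eqref{apriori}, a set of sites of volume $\theta|\Lambda|$ contains at most $C\sqrt\theta|\Lambda|$ particles. Hence, for large $n$,
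\[
|A|\ge a|\Lambda|,\qquad\text{with }a>0\text{ independent of }n .
\]

\emph{Step 3: the condensate is dense.} We claim that each non-dense site $i\in A$ lies within distance $C\#\gamma$ of a chain $\gamma$ that meets $A^\lambda$. Such a chain has $\#\gamma<n$, because the blocks of $A$ are clean. Take a long cluster that meets the block of $i$, and define $O$ and $\hat O$ as in Lemma~\ref{trace}.

If $i\in\hat O$, a shortest path from $O$ to $i$ starts at an occupied site and ends at a non-dense one. So it contains a defect, within distance $r$ of $i$.

Otherwise $i$ lies in a component $W$ of $\Z^d\setminus\hat O$, and $\partial W$ meets the block of $i$. The chain $\gamma$ of Lemma~\ref{trace} then meets $A^\lambda$, and $\bx(\partial W)$ has diameter at most $C\#\gamma\le Cn$. The complement of this box is connected and avoids $\partial W$. So the box contains $W$ or $W^c$. It is too small to contain the long cluster, hence it contains $W$. This proves the claim.

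By \eqref{small}, the number of non-dense sites in $A$ is therefore at most
\[
C\sum_{k<n}k^dT_k(A^\lambda)\le C\e^{-\tau\beta/2}\#A+Cn^{1-d}|\Lambda| .
\]
Put $u_3:=(\bar\rho+u_2)/2$. For large $\beta$, and then large $n$, it follows that $\#(X\cap A)\ge u_3|A|$.

\emph{Step 4: conclusion.} The upper bound in \eqref{blocks} for $A$ gives $p'_+(\mu)\ge u_3-\eta/a$. The lower bound for the remaining blocks, together with $p'_-(\mu)\le\bar\rho$, gives $\rho\ge p'_-(\mu)+a(u_3-\bar\rho)-\eta$. Let $\eta\downarrow0$.
\end{proof}

\section{Proofs of the main theorems}\label{s5}

\subsection{Proof of Theorem~\ref{main}}
Define
\[
\mu_\sat:=\sup\{\mu\le\mu_0:p'_-(\mu)\le\bar\rho\},\qquad\rho_\sat:=p'_-(\mu_\sat).
\]
Dropping the exclusion between clusters gives $\beta p(\mu)\le\sum_kw_k(\mu)$. By convexity, $p'_+(\mu)\le\beta p(\mu+1/\beta)$. With \eqref{Zk} and $E_k\ge ke_\infty$, this shows that
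\begin{equation}\label{mulow}
\mu_\sat\ge e_\infty-C/\beta .
\end{equation}
The convex function $p$ is positive and vanishes at $-\infty$, so $\rho_\sat>0$. Since $p'_-$ is left-continuous, $\rho_\sat\le\bar\rho$.

Let $\brho^*$ be any minimiser of $J_{\beta,\rho_\sat}$. By Proposition~\ref{sep}, it has $\rho^*_\infty=0$. Proposition~\ref{tail} then gives $\rho_\sat=\sum_kk\rho_k^*\le\e^{-c\beta}$. By Lemma~\ref{ideal}, for each fixed $k$,
\begin{equation}\label{star}
\rho^*_k=w_k(\mu_\sat)\big(1+O(\e^{-c\beta})\big).
\end{equation}
In particular $w_k(\mu_\sat)$ stays bounded as $\beta\to\infty$. By \eqref{Zk}, $\limsup\mu_\sat\le E_k/k$ for every $k$. With \eqref{mulow} we get $\mu_\sat\to e_\infty$.

It follows that $\beta^{-1}\log\rho_k^*\to-(E_k-ke_\infty)$ for each $k$. By Proposition~\ref{tail} there is $k_1$ such that, for large $\beta$, every state at any $\mu\le\mu_0$ satisfies
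\begin{equation}\label{rest}
\sum_{k>k_1}k\rho_k\le\e^{-2\beta\nu^*}.
\end{equation}
This proves \eqref{satlim}.

For large $\beta$ we have $\mu_\sat<\mu_0$. Thus $p'_-(\mu)>\bar\rho$ for all $\mu>\mu_\sat$, and $p'_+(\mu_\sat)\ge\bar\rho$. So every $\rho\in[\rho_\sat,\bar\rho]$ has chemical potential $\mu_\sat$, and $f(\beta,\cdot)$ is affine on this interval with slope $\mu_\sat$. Moreover, every chemical potential for a density $\rho\le\bar\rho$ is at most $\mu_\sat$. Part (4) therefore follows from Lemma~\ref{ideal} and Proposition~\ref{tail}.

Let $\rho<\rho_\sat$ have chemical potential $\mu$. Then $\mu<\mu_\sat$, so $p'_+(\mu)\le\rho_\sat\le\bar\rho$. By Proposition~\ref{sep}, every minimiser has $\rho_\infty=0$; for $\rho=\rho_\sat$ this was shown above. By Proposition~\ref{unique}, the minimiser is unique, and no two densities in $(0,\rho_\sat]$ share a chemical potential. The latter means that $f(\beta,\cdot)$ is strictly convex there. This proves (1) and (2).

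Finally let $\rho_\sat<\rho\le\bar\rho$, and let $\brho$ be a minimiser. Then $(\rho,\brho)$ and $(\rho_\sat,\brho^*)$ are different states at $\mu_\sat$. By Proposition~\ref{unique}, $\rho_\infty>0$. Lemma~\ref{ideal}, \eqref{star} and \eqref{rest} give
\[
\sum_kk\rho_k\le\sum_{k\le k_1}kw_k(\mu_\sat)+\e^{-2\beta\nu^*}\le\big(1+O(\e^{-c\beta})\big)\rho_\sat+\e^{-2\beta\nu^*}.
\]
In view of \eqref{satlim}, this proves (3).\qed

\subsection{Proof of Theorem~\ref{general}}
We rescale so that $v$ has range $1$. Choose $k_0$ with $E_{k_0}-k_0\mu_1<-2$. In this proof, sites are cubes of integer side $a>R$, divided into cubes of side one. By \eqref{Zk} we can take $a$ so large that a site carries a set of $k_0$-particle configurations of positive measure which keep distance $1$ from its boundary and have $H\le-1$ for all $\mu\ge\mu_1$. We call these configurations \emph{droplets}.

Lemmas~\ref{rep} and~\ref{crowd} and the bound \eqref{compr} remain valid, with the same proofs, for $v_0=v$, $\alpha=0$, $\mu\le\mu_2$, and $a$ in place of $b$. Constants now depend on $d,v,R,\mu_1,\mu_2$.

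Fix a state $(\rho,\brho)$ at $\mu\in[\mu_1,\mu_2]$, and fix $k$. For $t>0$, let $\G^t$ be the probability measure proportional to $\e^{tN_k}\G$. By convexity and \eqref{events},
\begin{equation}\label{tilt}
\E^tN_k\ge t^{-1}\log\E\,\e^{tN_k}\ge(\rho_k-o(1))|\Lambda| .
\end{equation}
Changing the configuration in one site changes $N_k$ by at most $C$. Below we either empty a set $T$ of sites, or make changes in a region whose size is bounded in terms of $k$. We take $t=t(k)$ so small that the tilt contributes a factor of at most $2^{\#T}$ in the first case, and at most $2$ in the second. Only $o(|\Lambda|)$ clusters of size $k$ lie within a bounded distance of the boundary of $\Lambda$, and we ignore them.

\emph{Step 1: the interface of a cluster.} Let $\mathcal C$ be a $k$-cluster that is not compressed, and let $O$ be the set of sites it meets. Call a site \emph{pure} if it lies in $O$ and contains only particles of $\mathcal C$. Let $W$ be the infinite component of the set of non-pure sites. Let $S$ be the set of sites of $W$ that belong to $O$ or are adjacent to it.

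Then $\partial W\subset S$. By Lemma~\ref{top}(b), applied with $A=O\cup W^c$, the set $S$ is connected. As in Lemma~\ref{trace}, $n:=\#S\ge ck^{1-1/d}$. The set $W$ is determined by $S$ and by the neighbours of $S$ that lie outside $W$. So there are at most $C^n|\Lambda|$ pairs $(W,S)$ with $\#S=n$. In any configuration, at most $C$ clusters give the same pair. We show that a given pair occurs with $\G^t$-probability at most $C^n\e^{-c\beta n}$.

Call the particles in $W$ that are not in $\mathcal C$ \emph{outer}, and all other particles \emph{inner}. Inner particles lie in $W^c\cup S$. They are more than $R$ away from the outer ones, since different components of non-pure sites are not adjacent. Each site of $S$ is empty or contains an outer particle, and it is equal or adjacent to a site that contains an inner particle.

\emph{Step 2: removing crowded sites.} Let $S^*$ be the set of sites within distance $10d$ of $S$. Empty the union $T$ of those components of crowded sites that meet $S^*$. By Lemma~\ref{crowd}, summing over the possible sets $T$ and their contents costs a factor of at most $\sum_T(2\e^{a^d-\beta})^{\#T}\le C^n$.

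It remains to bound the probability of the resulting configurations. They still split into inner and outer particles, located and separated as above. Each site of $S^*$ now holds at most $C$ particles. Each site of $S$ is equal or adjacent to an empty site, or else contains an outer particle within distance $2a\sqrt d$ of an inner one.

\emph{Step 3: many empty sites.} Suppose that the first alternative holds for at least $n/2$ sites. Then $S^*$ contains a set of at least $cn$ empty sites, and there are at most $C^n$ choices for it. Insert a droplet into each of these sites. This multiplies the weight by at least $C^{-n}\e^{c\beta n}$. So this case has probability at most $C^n\e^{-c\beta n}$.

\emph{Step 4: many close pairs.} Suppose that the second alternative holds for at least $n/2$ sites. Put $\eta:=\delta/8$, with $\delta$ from (V), and $j_1:=\lceil2a\sqrt d/\eta\rceil$. For $0\le j\le j_1$, let $n_j$ be the number of outer particles within distance $1+j\eta$ of an inner one. These particles lie within $3d$ sites of $S$. We have $n_0=0$ and $n_{j_1}\ge n/2$. Let $K\ge2$ be a large constant, and let $j<j_1$ be the largest index with $n_{j+1}\ge Kn_j$. Then $n_{j+1}\ge K^{-j_1}n/2$.

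Delete the outer particles counted by $n_j$. This raises $H$ by at most $Cn_j$. Then translate all inner particles by one vector $y$, taken from a fixed finite $\eta$-net on the sphere of radius $(j+4)\eta$. All distances between inner and outer particles remain above $1-4\eta$, so all new interactions are nonpositive.

Each of the remaining $n_{j+1}-n_j$ close outer particles comes within distance $1-2\eta$ of an inner particle for at least one $y$. Since $v\le-c$ on $[1-4\eta,1-2\eta]$, some $y$ lowers the energy by at least $c(n_{j+1}-n_j)$. The constants $c,C$ here do not depend on $K$. For large $K$, the two operations together therefore lower $H$ by at least $c'n$.

The translation preserves Lebesgue measure. Integrating over the deleted particles gives a factor of at most $\e^{|S^*|}\le C^n$. In the final configuration, a particle more than $3d$ sites away from $S$ is outer if it lies in $W$, and inner otherwise. The other particles came from $S^*$, so there are at most $Cn$ of them. Given $y$, the translation can thus be undone in at most $2^{Cn}$ ways. This case also has probability at most $C^n\e^{-c\beta n}$.

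\emph{Step 5: conclusion.} Sum over $(W,S)$, and use \eqref{compr} for the compressed clusters. With \eqref{tilt} we obtain, for large $\beta$ independent of $k$,
\[
\rho_k\le2(C\e^{-\beta})^k+\sum_{n\ge ck^{1-1/d}}C^n\e^{-c\beta n}\le\e^{-c'\beta k^{1-1/d}} .
\]
By \eqref{Zk}, $w_{k_0}(\mu)\ge2$ for large $\beta$. Since $\rho_{k_0}\le1$, Lemma~\ref{ideal} gives $\rho\ge(2k_0V_R)^{-1}$. As $\sum_kk\rho_k$ is exponentially small in $\beta$, it follows that $\rho_\infty\ge c$.\qed

\appendix
\section{A lemma on lattice boundaries}

We regard $\Z^d$ as a graph in which sites at $\ell^\infty$-distance one are joined. A \emph{triangle} consists of three mutually adjacent sites. The following argument is that of Tim\'ar \cite{Ti}.

\begin{lemma}\label{top}\leavevmode
\begin{itemize}
\item[(a)] If a set $E$ of edges contains an even number of the edges of every triangle, then there is $\chi\colon\Z^d\to\{0,1\}$ that changes its value exactly along the edges of $E$.
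\item[(b)] If $A$ and $W$ are connected and $A\cup W=\Z^d$, then the sites of $W$ that belong to $A$ or are adjacent to it form a connected set.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The vertices of an elementary lattice cube are mutually adjacent. So, modulo $2$ and modulo triangles, every cycle equals a nearest-neighbour cycle. Such a cycle is a sum of elementary squares, and each square is a sum of two triangles. Hence every cycle contains an even number of edges of $E$. Let $\chi(i)$ be the parity of the number of edges of $E$ on a path from $0$ to $i$.

(b) Let $A'$ consist of $A$ and its neighbours, and let $S$ be a component of $A'\cap W$. Let $E$ be the set of edges from $S$ to $W^c$. A triangle with an edge in $E$ has a vertex in $W^c\subset A$, so its third vertex lies in $S$ or in $W^c$. Thus (a) applies. The function $\chi$ is constant on $W$, say zero. Then $\chi+\1_S$ does not change along any edge of $A'$. It therefore equals one on $A'$, which means that $S=A'\cap W$.
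\end{proof}

\end{document}
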